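\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{defi*}{Definition}
\newtheorem*{claim*}{Claim}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BFB}{\mathbf B}
\newcommand{\BFG}{\mathbf G}
\newcommand{\BFW}{\mathbf W}
\newcommand{\BE}{\mathbb E}
\newcommand{\D}{\partial}
\DeclareMathOperator{\bconst}{\mathbf{const}}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The least genus of a surface subgroup of a random group}
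\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a random group at density $0<d<\frac12$, with $m\ge2$ generators and relators of even length $n$. We prove that the least genus of a closed orientable surface subgroup of $G$ is
$$\frac{(1-2d)\cdot\log(2m-1)\cdot n}{4\log n+8\log\log n+O(1)}.$$
Below this threshold every homomorphism from a surface group to $G$ lifts to the free group. The proof rests on a count of immersed trivalent fat graphs whose genus grows with their length.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the smallest closed surfaces inside a random group. We fix once and for all a free group $F$ of rank $m\ge2$ with a basis, and a number $d\in(0,\frac12)$, and we set $q=2m-1$. Let $\BFW(n)$ be the set of cyclically reduced words of length $n$. The {\em random group at density $d$ and length $n$} is
$$G=F/\langle\!\langle r_1,\dots,r_N\rangle\!\rangle,\qquad N=\lfloor q^{dn}\rfloor,$$
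where the $r_i$ are independent and uniformly distributed in $\BFW(n)$. With probability tending to $1$ this group is infinite and hyperbolic \cite{Gromov,Ollivier,Invitation}.

Gromov asked whether every one-ended hyperbolic group has a {\em surface subgroup}, by which we mean a subgroup isomorphic to the fundamental group of a closed orientable surface of positive genus. Kahn and Markovi\'c \cite{KM} found such subgroups in closed hyperbolic $3$-manifold groups, and Calegari and Walker \cite{CW} found them in random groups. The surfaces of Calegari and Walker have genus $O(n)$. On the other hand, no fixed genus occurs when $n$ is large. This follows for instance from the work of Kharlampovich--Sklinos \cite{KS} (for $d<\frac1{16}$) and Massalha \cite{Massalha} on equations in random groups. So how large is
$$\genus(G)=\text{the least genus of a surface subgroup of }G\,?$$
The results of Calegari--Maher \cite{CM} and Calegari--Walker \cite{Rigidity} on the stable commutator length of random words point to the scale $n/\log n$. We are however not aware of any construction of surface subgroups of that size. Our main theorem computes $\genus(G)$ up to an error of order $n/(\log n)^2$.

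\begin{sat}\label{main}
There is $K=K(m,d)$ such that, for even $n$ and with probability $1-O(e^{-n/\log n})$, we have
$$\frac{(1-2d)\cdot n\log q}{4\log n+8\log\log n+K}\le\genus(G)\le\frac{(1-2d)\cdot n\log q}{4\log n+8\log\log n-K}.$$
The upper bound holds even if one only allows quasi-isometrically embedded subgroups.
\end{sat}

The lower bound has little to do with injectivity. Say that a homomorphism to $G$ {\em lifts} if it factors through the quotient map $F\to G$. Since surface groups are not free, the inclusion of a surface subgroup never lifts.

\begin{sat}\label{lift}
There is $K=K(m,d)$ such that the following holds with probability $1-O(e^{-n/\log n})$, for $n$ of either parity. If $\Sigma$ is a closed orientable surface of genus at most
$$\frac{(1-2d)\cdot n\log q}{4\log n+8\log\log n+K},$$
then every homomorphism $\pi_1(\Sigma)\to G$ lifts.
\end{sat}

For even $n$ the two theorems thus locate the value of $g$ at which the equation $[x_1,y_1]\cdots[x_g,y_g]=1$ acquires solutions in $G$ that do not come from solutions in $F$.
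\medskip

The idea behind both results comes from a paper of Erlandsson and Souto \cite{ES}. They showed that the number of closed geodesics of length at most $L$ and commutator length $g$ in a closed hyperbolic surface $\Sigma$ is asymptotic to
\begin{equation}\label{eq ES}
\frac{2\cdot L^{6g-4}\cdot e^{L/2}}{12^g\cdot g!\cdot(3g-2)!\cdot\vol(T^1\Sigma)^{2g-1}}.
\end{equation}
Their method is to count length minimizing realizations of trivalent fat graphs, and then to prove that different realizations seldom have the same boundary. Analogues of \eqref{eq ES} in free groups are due to Park \cite{Park} for $g=1$ and to Chakraborty--Choi--Nag \cite{CCN} for every $g$. The latter also obtain the order of growth in all non-elementary hyperbolic groups. In all these results $g$ is fixed.

Up to a factor exponential in $g$ and a power of $L$, the quantity \eqref{eq ES} is $(L^6/g^4)^g\cdot e^{L/2}$. We need to know that, in the free group, this formula remains valid when the genus is as large as a constant times $n/\log n$. Let $\BFB_g(n)$ be the set of words in $\BFW(n)$ which are products of at most $g$ commutators.

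\begin{sat}\label{count}
For all $0<a<b<\frac14\log q$ there is $C$ such that
$$\left(\frac{n^6}{C\cdot g^4}\right)^g\cdot q^{n/2}\le\vert\BFB_g(n)\vert\le\left(\frac{C\cdot n^6}{g^4}\right)^g\cdot q^{n/2}$$
whenever $n$ is even and large and $a\frac n{\log n}\le g\le b\frac n{\log n}$.
\end{sat}

Let us explain how these statements fit together. The threshold in Theorem \ref{main} is the genus at which $\BFB_g(n)$ reaches the size $q^{(1-d)n}$, that is, at which it starts containing relators. If a relator is the boundary of a fat graph of genus $g$, then capping off this boundary gives a map of a closed surface to the presentation complex. For this map to have a chance of being $\pi_1$-injective we want the graph to be immersed in the rose. Immersed trivalent graphs are the counterpart here of the critical realizations of \cite{ES}. We produce them by attaching handles at random, one after the other. The main point is that this process yields enough {\em different} boundary words. We prove this by showing that the last handle can be located in the boundary word at a small cost in entropy.

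It then remains to see that the other relators neither destroy our surface nor conspire to build a smaller one. Both facts follow from one inequality about the ways in which random relators can be glued to each other. That inequality is a variant of the Gromov--Ollivier estimate for van Kampen diagrams \cite{Ollivier,Invitation}; non-planar versions for complexes of bounded size are due to Odrzyg\'o\'zd\'z \cite{Odr}. The plan of proving injectivity from the slow growth of paths in a fat graph with long edges, together with a convexity property of its boundary, is that of Calegari and Walker \cite{CW}. We do not use their construction of fat graphs or their results.

\begin{bem}
Our construction needs $n$ to be even and $d$ to be positive. In Section \ref{sec comments} we say what is and what is not proved in the remaining cases.
\end{bem}

\subsection*{Section-by-section summary}
In Section \ref{sec patterns} we count the ways of gluing polygons into a surface of given genus, and deduce the upper bound in Theorem \ref{count}. Section \ref{sec good} contains the random construction of fat graphs and the lower bound. The inequality about random relators is proved in Section \ref{sec seams}. We use it in Section \ref{sec lift} to prove Theorem \ref{lift}, and again in Section \ref{sec main} to prove Theorem \ref{main}. Section \ref{sec comments} collects some comments.

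\bigskip
\centerline{\bf Notation.}
\smallskip

Graphs are finite and all their edges have length one. A graph is {\em trivalent} if it is a subdivision of a graph whose vertices all have valence three. Its {\em branches} are the paths into which the vertices of valence three cut it. A path is {\em reduced} if it does not backtrack.

A {\em labelling} assigns to each oriented edge a basis element of $F$ or the inverse of one, with opposite orientations getting inverse letters. A labelled graph is {\em immersed} if the edges leaving any given vertex have distinct labels. In an immersed graph reduced paths have reduced labels. Also, two paths with the same label either coincide or use different edges at every step.

A {\em fat graph} is a graph with a cyclic order of the edges at each vertex. It has {\em genus $g$} if its thickening is a surface of genus $g$ with one boundary component. This boundary defines a closed path $\D Y$ in the fat graph $Y$, which crosses each oriented edge exactly once. We always start $\D Y$ at a marked corner, and we call its label the {\em boundary word}. If $I$ is an interval of positions in a word $w$ or in $\D Y$, then $w[I]$ and $\D Y[I]$ are the corresponding subword and subpath.

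Logarithms are natural, and $n$ is always assumed to be large. We write $\bconst$ for a positive constant, possibly different at each occurrence, which does not depend on $n$ or $g$.

\section{Gluing polygons}\label{sec patterns}
In this section we bound the number of closed surfaces of given genus which can be made out of a few $n$-gons. We start with the only fact about random words that we will use.

\begin{lem}\label{prescribed}
Take $j$ independent uniform elements of $\BFW(n)$, and order their $jn$ letters first by word and then by position. Suppose that at each of $\kappa$ given places the letter is required to be a given function of the preceding letters. The probability that all requirements are met is at most $2^jq^{-\kappa}$.
\end{lem}
\begin{proof}
In a uniform reduced word, each letter takes any given value with conditional probability at most $1/q$, given the preceding letters. Such a word is cyclically reduced with probability at least $(q-1)/q\ge\frac12$.
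\end{proof}

Note also that $\vert\BFW(n)\vert\le(q+1)q^{n-1}\le2q^n$.

\subsection*{Patterns}
Take $k$ numbered and oriented $n$-gons, each with a marked corner. A {\em pattern with $k$ faces} is a pairing of their $kn$ sides such that gluing paired sides, reversing orientation, gives a connected surface without vertices of valence one. The {\em genus} of the pattern is that of this closed surface.

\begin{lem}\label{patterns}
For every $k$ there is $C$ such that, for $\sqrt n\le g\le n$, there are at most $(C\cdot n^6/g^4)^g$ patterns with $k$ faces and genus at most $g$.
\end{lem}
\begin{proof}
As $g\ge\sqrt n$, we can ignore factors which are polynomial in $n$. We can thus fix the genus $g'\le g$, forget the marked corners and the numbering of the faces, and discard the patterns whose $1$-skeleton is a circle.

Erase the vertices of valence two from the $1$-skeleton, and split each vertex of valence larger than three by inserting edges of length zero. We get a connected fat graph $X$ with $V=4g'-4+2k$ vertices, all of valence three, and with $\frac32V\le6g+3k$ edges. The pattern is determined by $X$ and by the lengths of these edges, which are non-negative integers with sum $kn/2$.

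There are at most $(3V)^{3V/2}$ ways of pairing the legs of $V$ numbered tripods. Each $X$ arises from at least $3^VV!/(3V)$ of them, because an automorphism of a connected fat graph is determined by the image of one half-edge. Hence there are at most $(\bconst\cdot V)^{V/2}\le\bconst^g\cdot g^{2g}$ choices for $X$. For the lengths there are at most
$$\binom{kn/2+6g+3k}{6g+3k}\le\left(\bconst\cdot\frac ng\right)^{6g}$$
choices. The claim follows.
\end{proof}

Culler \cite{Culler} proved that if $w\in\BFW(n)$ is a product of $g$ commutators, then there is a pattern with one face and genus at most $g$ in which paired sides carry inverse letters of $w$. A pattern prescribes $n/2$ of the letters in terms of earlier ones, so by Lemma \ref{prescribed} it accounts for at most $4q^{n/2}$ words. The upper bound in Theorem \ref{count} now follows from Lemma \ref{patterns}.

\subsection*{The threshold}
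Let us get an elementary computation out of the way. For $K\in\mathbb R$ set
$$g_K=\left\lfloor\frac{(1-2d)\cdot n\log q}{4\log n+8\log\log n+K}\right\rfloor.$$

\begin{lem}\label{threshold}
Given $C\ge1$, for every sufficiently large $K$ and then every sufficiently large $n$ we have
\begin{align*}
(C\cdot n^6/g^4)^g&\le q^{(\frac12-d)n}\cdot e^{-n/\log n}&&\text{if }g=g_K,\\
(C^{-1}\cdot n^6/g^4)^g&\ge q^{(\frac12-d)n}\cdot e^{n/\log n}&&\text{if }g=g_{-K}.
\end{align*}
\end{lem}
\begin{proof}
For $g=g_{\pm K}$ we have $\log(n^6/g^4)=2\log n+4\log\log n+c_0+o(1)$, where $c_0$ depends only on $m$ and $d$. Therefore
$$g\cdot\log\frac{C^{\pm1}n^6}{g^4}=\left(\tfrac12-d\right)n\log q\cdot\left(1+\frac{2c_0\pm2\log C\mp K+o(1)}{4\log n}\right).\qedhere$$
\end{proof}

\section{Counting immersed fat graphs}\label{sec good}
Our goal here is the lower bound in Theorem \ref{count}. We prove it for words which bound a particularly well-behaved graph.

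\begin{defi*}
Let $\beta\in(0,1)$, and let $Y$ be an immersed trivalent fat graph of genus $g$ whose boundary word $w$ has length $n$. We say that $Y$ is {\em $\beta$-good} if
\begin{enumerate}
\item every branch has length between $\sqrt{\log n}$ and $(\log n)^2$, and
\item for every interval $I$ of length at least $\beta n$, the only path in $Y$ with label $w[I]$ is $\D Y[I]$.
\end{enumerate}
\end{defi*}

Condition (2) is modelled on the convexity property used in \cite{CW}. The boundary word of such a graph belongs to $\BFB_g(n)$, so the following proposition completes the proof of Theorem \ref{count}.

\begin{prop}\label{good}
For all $0<a<b<\frac14\log q$ and $\beta\in(0,1)$ there is $C$ with the following property. If $n$ is even and large and $a\frac n{\log n}\le g\le b\frac n{\log n}$, then at least
$$\left(\frac{n^6}{C\cdot g^4}\right)^g\cdot q^{n/2}$$
words in $\BFW(n)$ are boundary words of $\beta$-good fat graphs of genus $g$.
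\end{prop}

We will use several times the following observation. At a vertex of valence three, $\D Y$ makes each of the three turns in only one direction. Hence
\begin{equation}\label{eq both}
\text{a path over which }\D Y\text{ runs in both directions lies in a branch.}
\end{equation}

\subsection*{Attaching handles at random}
Set $\ell=\frac n{4g}$. This number is comparable to $\log n$, and since $b<\frac14\log q$ there are constants $\theta>0$ and $\eta\in(0,\frac1{100})$ such that the integers
$$s=\lceil\eta\ell\rceil\quad\text{and}\quad t=\lceil(1-2\eta)\ell\rceil$$
satisfy
\begin{equation}\label{eq t}
q^t\ge n^{1+\theta}.
\end{equation}
Let $L_2=\lfloor2\ell\rfloor$ and $L_{2g}=2g\ell=n/2$. For $2<j<2g$ choose $L_j$ independently and uniformly among the integers in $[(j-\eta)\ell,j\ell]$. There are at least $\eta\ell/2$ of these, and all differences $L_j-L_{j-1}$ lie in $[(1-\eta)\ell,(1+\eta)\ell]$.

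We now build trivalent fat graphs $Y_1\subset\dots\subset Y_g$, where $Y_i$ has genus $i$ and $L_{2i}$ edges, and where all branches have length at least $s$. Let $Y_1$ be a theta graph with the fat structure of genus one, whose three branches have total length $L_2$ and differ in length by at most $1$. Mark a corner at one of its two vertices of valence three.

Suppose that we have $Y_{i-1}$. A set of four corners is {\em admissible} if they sit at four vertices which are at distance at least $s$ from each other and from the vertices of valence three. The graph has at least $L_{2i-2}-2(i-1)$ vertices, and fewer than $4(i-1)$ of them have valence three. Each of the latter rules out at most $3s$ vertices, and each vertex already chosen rules out at most $2s$ more. So, at each of the four choices at least $(i-1)\ell$ vertices are available, and there are at least
\begin{equation}\label{eq choices}
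\tfrac1{24}\big((i-1)\ell\big)^4
\end{equation}
admissible sets. Choose one uniformly, and let $p=(p_1,p_2,p_3,p_4)$ be the positions of its corners along $\D Y_{i-1}$, in increasing order. We obtain $Y_i$ by attaching two new paths, which we call {\em ears}. The first has length $L_{2i-1}-L_{2i-2}$ and goes from the corner $p_1$ to the corner $p_3$. The second has length $L_{2i}-L_{2i-1}$ and goes from $p_2$ to $p_4$. If $p$ cuts $\D Y_{i-1}$ into five paths $U_0,\dots,U_4$ and the ears are $x$ and $y$, then
\begin{equation}\label{eq handle}
\D Y_i=U_0\,x\,U_3\,y^{-1}\,U_2\,x^{-1}\,U_1\,y\,U_4.
\end{equation}
In particular the boundary is still connected and the genus has gone up by one. On the level of words, this is the reverse of the move by which commutator length is computed in \cite{BIF}.

All branches of $Y_i$ have length between $s$ and $2\ell$. Moreover $Y_i$ has girth larger than $t$. Indeed, an embedded cycle is either contained in $Y_1$, or contains the whole of the last ear of which it uses an edge.

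To label the graphs, order the edges by going first through the three branches of $Y_1$ and then through the ears in order of appearance, each from one end to the other. In this order, give to each edge a label chosen uniformly among those that keep the labelled part immersed. At most $3$ of the $2m\ge4$ letters are forbidden, so this is always possible. Call an edge {\em exceptional} if it is the first or last edge of an ear or of a branch of $Y_1$. For all other edges there are exactly $q$ choices.

The unlabelled graphs are built without looking at the labels. We may thus think either that each handle is labelled as soon as it is attached, or that all labels are chosen at the end. Let $w_i$ be the boundary word of $Y_i$. Note that $w_g\in\BFW(n)$.

\subsection*{Coincidences}
We next check that paths in our graphs rarely have the same label.

\begin{lem}\label{coincide}
Condition on the unlabelled graphs. Let $P\neq Q$ be reduced paths in $Y_i$ of the same length. Suppose that $Q$ uses $\nu$ different edges, and that $e$ of the edges used by $P$ or $Q$ are exceptional. Then $P$ and $Q$ have the same label with probability at most $q^{e-\nu/2}$. If $Q$ is embedded and has no edge in common with $P$, this probability is at most $q^{e-\nu}$.
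\end{lem}
\begin{proof}
We may assume that at every step $P$ and $Q$ use different edges, because otherwise the probability is zero. Link these two edges, for every step. This partitions the edges used by $P$ or $Q$ into connected classes, each with at least two elements. If the labels of $P$ and $Q$ agree, then in each class the label of the earliest edge determines all the others. So, at least $\nu/2$ labels are determined by earlier ones. Under the additional assumption each edge of $Q$ is in exactly one link, and each link involves exactly one such edge. The links then form a forest, and $\nu$ labels are determined. Finally, a non-exceptional edge takes a prescribed label with conditional probability at most $1/q$.
\end{proof}

\begin{lem}\label{likely good}
The graph $Y_g$ is $\beta$-good with probability at least $1-e^{-cn}$, for some constant $c>0$.
\end{lem}
\begin{proof}
Condition (1) always holds. If (2) fails, then there are an interval $I$ of length $\lceil\beta n\rceil$ and a reduced path $P\neq\D Y_g[I]$ with the same label as $Q=\D Y_g[I]$. There are at most $n$ choices for $I$. Since branches have length at least $s$, there are at most $n\cdot2^{n/s+1}=e^{o(n)}$ choices for $P$. The path $Q$ uses at least $\beta n/2$ edges, and the whole graph has only $4g+2=o(n)$ exceptional edges. By Lemma \ref{coincide}, each pair $(P,Q)$ contributes at most $q^{-\beta n/4+o(n)}$.
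\end{proof}

A {\em match} in a word $w$ is a pair of disjoint intervals $I<I'$ with $w[I']=w[I]^{-1}$. One extends a match by adding a position to the left of $I$ and one to the right of $I'$, or one to the right of $I$ and one to the left of $I'$, provided that the result is still a match. Every match extends to a unique {\em maximal} one. Since $Y_i$ is immersed and trivalent, the two sides of any branch form a maximal match in $w_i$. Let $M(w)$ be the number of maximal matches of length at least $t$ in $w$.

\begin{lem}\label{matches}
We have $\BE M(w_i)\le8g$ for all $i$.
\end{lem}
\begin{proof}
Every maximal match that we are counting extends a match $(I,I')$ of length exactly $t$. Let $Q=\D Y_i[I]$, and let $P$ be the reverse of $\D Y_i[I']$. These paths have the same label, and they are embedded because the girth is larger than $t$. If $P=Q$, then by \eqref{eq both} our maximal match consists of the two sides of a branch, and there are fewer than $6g$ branches.

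Consider now the pairs of intervals with $P\neq Q$. A path of length $t$ meets a bounded number of vertices of valence three, and hence a bounded number of exceptional edges. There are at most $n^2$ pairs in all, and for at most $2nt^2$ of them $P$ and $Q$ share an edge. By Lemma \ref{coincide} and \eqref{eq t}, the expected number of pairs which are matches is at most
$$\bconst\cdot\left(n^2q^{-t}+nt^2q^{-t/2}\right)\le\bconst\cdot\left(n^{1-\theta}+t^2n^{1/2}\right)\le2g.\qedhere$$
\end{proof}

\subsection*{Entropy}
We are ready to show that the word $w_g$ is widely spread out. We write $H$ for Shannon entropy.

\begin{proof}[Proof of Proposition \ref{good}]
Consider the step from $Y_{i-1}$ to $Y_i$, and denote the labels of the two ears also by $x$ and $y$. Both ears are branches of $Y_i$ of length at least $t$, so they give two of the $M(w_i)$ maximal matches. By \eqref{eq handle}, from $w_i$ and these two matches we can read off $w_{i-1}$, $p$, $x$ and $y$. Jensen's inequality and Lemma \ref{matches} give
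$$H(w_{i-1},p,x,y)\le H(w_i)+2\cdot\BE\log M(w_i)\le H(w_i)+2\log(8g).$$

On the other hand, condition on everything that has happened up to the labelled graph $Y_{i-1}$. Then $p$ is uniform in a set whose size is at least \eqref{eq choices}, and the lengths of $x$ and $y$ are uniform among at least $(\eta\ell/2)^2$ possibilities. Given these data, all but four of the new letters are chosen uniformly among $q$ values. Since further conditioning can only decrease entropy, we get
\begin{align*}
H(p,x,y\mid w_{i-1})\ge{}&4\log\big((i-1)\ell\big)+2\log\ell\\
&+\BE(L_{2i}-L_{2i-2})\cdot\log q-\bconst.
\end{align*}
For $i=g$ one of the two terms $\log\ell$ that come from the lengths is missing, because $L_{2g}$ is not random. Combining the two estimates and adding over $i=2,\dots,g$, we find
\begin{align*}
H(w_g)&\ge\frac n2\log q+4\log\big((g-1)!\big)+6g\log\ell-2g\log g-\bconst\cdot g\\
&\ge\frac n2\log q+g\log\frac{n^6}{g^4}-\bconst\cdot g,
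\end{align*}
where we have used Stirling's formula and $\ell=n/4g$.

Let $\BFG$ be the set of words that we want to count. By Lemma \ref{likely good} we have $w_g\in\BFG$ with probability at least $1-e^{-cn}$. Hence
$$H(w_g)\le\log2+\log\vert\BFG\vert+e^{-cn}\log\vert\BFW(n)\vert\le\log\vert\BFG\vert+1,$$
and the proposition follows.
\end{proof}

\begin{bem}
Each ear can be attached in about $n^2$ ways, has about $\log n$ possible lengths, and is afterwards one of about $n/\log n$ candidates. The net gain of $n(\log n)^2$ per ear is the source of the denominator $4\log n+8\log\log n$ in Theorem \ref{main}.
\end{bem}

\section{Gluing random relators}\label{sec seams}
We now turn to the relators $r_1,\dots,r_N$. We will show that, on average, not much more than $dn$ letters per face can be used up by long identifications. We allow identifications with paths in a fixed labelled graph $Z$, possibly empty.

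\begin{defi*}
A {\em system} consists of finitely many {\em faces} and {\em seams}. Each face has an index $i$, and is a copy of the word $r_i$. A seam is either
\begin{itemize}
\item[(a)] a pair of intervals in two faces, possibly the same face, which carry equal or inverse words, and which are not copies of the same interval of the same $r_i$, or
\item[(b)] an interval in a face which carries the label of a reduced path in $Z$.
\end{itemize}
The intervals which appear in the seams are required to be pairwise disjoint in the disjoint union of the faces. The {\em length} of a seam is the length of one of its intervals. The {\em graph} of the system has the faces as vertices and the seams of type {\rm(a)} as edges.
\end{defi*}

\begin{prop}\label{seams}
For every $\epsilon>0$ there are $A,c>0$ with the following property. Let $n$ be large, let $\tau=\lceil A\log n\rceil$, and let $Z$ be a labelled graph with at most $n^2$ reduced paths of length $\tau$. Let $r_1,r_2,\dots$ be at most $q^{dn}$ independent uniform elements of $\BFW(n)$. Then, with probability at least $1-e^{-cn}$, in every system with $k$ faces and $\sigma$ seams whose graph embeds in an orientable surface of genus at most $n$, the total length of the seams is at most
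$$(d+\epsilon)\cdot kn+\sigma\tau.$$
\end{prop}

The point is that $A$ is a constant, and that there is no restriction on $k$. For large $k$ we will use, in place of the usual local-to-global principle for hyperbolicity, the separator theorem of Gilbert, Hutchinson and Tarjan \cite{GHT}. It asserts that if a graph with $v$ vertices embeds in an orientable surface of genus $h$, then one can delete at most $\bconst\cdot\sqrt{(h+1)v}$ vertices so that each remaining component has at most $\frac23v$ vertices. The constant is absolute.

\begin{proof}
Consider an ordered list of $j\le n^2$ relators with distinct indices. A {\em window} is an interval of length $\tau$ in one of them. Call a window {\em old} if it carries the label of a reduced path in $Z$, or if the word it carries, or the inverse of that word, is carried by a window which starts earlier in the list. A letter is {\em old} if it belongs to an old window.

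Two intervals of a reduced word which carry inverse words are disjoint, since otherwise their intersection would carry a non-trivial reduced word equal to its inverse. So, once we are told why a window is old, each of its letters is a known function of earlier letters.

\begin{claim*}
If $A$ is large enough then, with probability at least $1-e^{-cn}$, every list of $j\le n^2$ relators has at most $(d+\frac\epsilon2)jn$ old letters.
\end{claim*}

Indeed, a minimal family of old windows covering all old letters covers each letter at most twice, and so has at most $2jn/\tau$ members. For each member record its place, and the earlier window or the path in $Z$ that makes it old. There are fewer than $n^7$ possibilities for each member, and thus at most $n^{14jn/\tau}\le e^{14jn/A}$ possible records. Choose $A$ so that this is at most $q^{\epsilon jn/4}$. By Lemma \ref{prescribed}, a given record which covers more than $(d+\frac\epsilon2)jn$ letters is correct with probability at most $2^jq^{-(d+\epsilon/2)jn}$. There are at most $q^{djn}$ lists, so the claim fails with probability at most $\sum_{j\ge1}(2q^{-\epsilon n/4})^j$. This proves the claim, and from now on we assume that its conclusion holds.
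\medskip

Suppose first that a system has $k\le n^2$ faces. Following Ollivier, list the relators that appear in it in order of decreasing multiplicity $\mu_1\ge\dots\ge\mu_j$, and set $\mu_{j+1}=0$. Let $\kappa_i$ be the number of old letters in the $i$-th relator of the list. Each seam of length at least $\tau$ has an interval which consists of old letters: the only interval if the seam is of type (b), and the one which starts later in the list if it is of type (a). These intervals are disjoint. Applying the claim to the initial segments of the list, we get that their total length is at most
\begin{equation}\label{eq abel}
\sum_i\mu_i\kappa_i=\sum_i(\mu_i-\mu_{i+1})(\kappa_1+\dots+\kappa_i)\le\left(d+\tfrac\epsilon2\right)kn.
\end{equation}

If $k>n^2$, apply the separator theorem repeatedly to the components of the graph of the system, until none has more than $n^2$ vertices. When a component with $v$ vertices is split, charge each of its vertices $\bconst\cdot\sqrt{n/v}$ for the deletion. The sizes of the successive components containing a given vertex decrease geometrically, and those which get split are larger than $n^2$. So each vertex is charged at most $\bconst/\sqrt n$ in all, and we delete at most $\bconst\cdot k/\sqrt n$ faces. The seams which involve a deleted face have total length at most $\bconst\cdot k\sqrt n\le\frac\epsilon2kn$. To each remaining component we apply \eqref{eq abel}.

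In both cases the seams of length at least $\tau$ have total length at most $(d+\epsilon)kn$. The other seams contribute at most $\sigma\tau$.
\end{proof}

\section{Surfaces of small genus}\label{sec lift}
In this section we prove Theorem \ref{lift}. A {\em closed diagram} is a pattern in which every face has an index $i$ and reads $r_i$, starting at its marked corner and going in one of the two directions, in such a way that the letters on glued sides define a labelling of the $1$-skeleton. Each side of a face corresponds to a position in its relator. The diagram is {\em reduced} if no two glued sides have both the same index and the same position. The following is standard, but we recall the argument.

\begin{lem}\label{diagram}
Let $\Sigma$ be a closed orientable surface of genus $g$. If some homomorphism $\pi_1(\Sigma)\to G$ does not lift, then there is a reduced closed diagram of genus at most $g$.
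\end{lem}
\begin{proof}
Represent the homomorphism by a map from $\Sigma$ to the presentation complex. By transversality we may assume that finitely many disjoint discs are mapped onto $2$-cells by their characteristic maps, and that the rest of $\Sigma$ is mapped to the rose, transversely to the midpoints of the petals. Choose such a map with as few discs as possible. There is at least one, because the homomorphism does not lift.

The preimages of the midpoints include arcs which pair up the sides of the discs. Suppose that an arc joins two sides with the same index and position. Then the two discs, together with a band around the arc, form a disc whose boundary is null-homotopic in the rose. We can redefine the map on this disc so that it takes values in the rose. This does not change the homomorphism, and it contradicts minimality.

Now take a connected component of the union of the discs and the arcs, and glue its discs as the arcs indicate. There are no vertices of valence one, since the relators are cyclically reduced. We get a reduced closed diagram. Its surface is obtained by capping off the boundary of a subsurface of $\Sigma$, so it has genus at most $g$.
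\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
By Lemma \ref{diagram} it is enough to rule out reduced closed diagrams of genus at most $g=g_K$, for some large $K$.

We first bound the number $k$ of faces of such a diagram. Cut its $1$-skeleton at the vertices of valence at least three and at the marked corners. Suppose that we cut at $v$ vertices and get $\sigma$ arcs. Then $v-\sigma\ge2-2g-k$ by Euler's formula, and $2\sigma\ge3v-k$ by counting valences. Hence $\sigma\le6g+4k$. The arcs are the seams of a system, they have total length $kn/2$, and the graph of the system embeds in the surface. Apply Proposition \ref{seams} with $Z$ empty and $\epsilon=\frac14(1-2d)$. Outside of an event of probability $e^{-cn}$, all the diagrams in question satisfy
$$\tfrac14(1-2d)\cdot kn\le(6g+4k)\cdot\tau.$$
Since $g\le n\log q/\log n$ and $\tau=\lceil A\log n\rceil$, it follows that $k\le k_0$, for some $k_0$ which depends only on $m$ and $d$.

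For $k\le k_0$ we use a union bound. Fix a pattern with $k$ faces. Fix also the direction in which each face is to be read, and the partition of the faces into classes with the same index; there are boundedly many ways of doing so. We may assume that no two glued sides have the same class and position. Order the classes by decreasing size $\mu_1\ge\dots\ge\mu_j$, set $\mu_{j+1}=0$, and order the pairs (class, position) lexicographically. Let $\kappa_i$ be the number of positions at which some face of class $i$ is glued to a side with an earlier pair. Each of the $kn/2$ edges has a later side, so $\sum\mu_i\kappa_i\ge kn/2$. Setting $\Delta_i=\kappa_1+\dots+\kappa_i-i\cdot dn$, we get
$$\sum_i(\mu_i-\mu_{i+1})\Delta_i=\sum_i\mu_i(\kappa_i-dn)\ge k\cdot\left(\tfrac12-d\right)n.$$
The coefficients $\mu_i-\mu_{i+1}$ are non-negative and add up to $\mu_1\le k$. Hence $\Delta_i\ge(\frac12-d)n$ for some $i$. By Lemma \ref{prescribed}, the probability that there are relators which can fill the first $i$ classes is at most
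$$N^i\cdot2^i\cdot q^{-(\kappa_1+\dots+\kappa_i)}\le2^{k_0}\cdot q^{-(\frac12-d)n}.$$
This last computation is Ollivier's \cite{Ollivier,Invitation}. We now multiply by the number of patterns, given by Lemma \ref{patterns}. The probability that there is a reduced closed diagram with at most $k_0$ faces and genus at most $g$ is bounded by
$$\left(\frac{C\cdot n^6}{g^4}\right)^g\cdot q^{-(\frac12-d)n},$$
where $C$ does not depend on $K$. By Lemma \ref{threshold}, this is at most $e^{-n/\log n}$ if $K$ is large enough.
\end{proof}

\section{Proof of the main theorem}\label{sec main}
The lower bound in Theorem \ref{main} follows from Theorem \ref{lift}, so what is left to prove is this:

\begin{named}{Upper bound in Theorem \ref{main}}
There is $K$ such that, for even $n$ and with probability $1-O(e^{-n/\log n})$, the group $G$ has a quasi-isometrically embedded surface subgroup of genus $g_{-K}$.
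\end{named}

Throughout this section we set
$$\epsilon=\beta=\frac{1-2d}{30},$$
and we let $\tau$ and $c$ be as in Proposition \ref{seams} for this $\epsilon$.

\subsection*{Finding a relator}
Apply Proposition \ref{good} with $a=\frac18(1-2d)\log q$ and $b=\frac14(1-d)\log q$, and let $K$ be given by Lemma \ref{threshold} for the resulting $C$. Set $g=g_{-K}$. The set $\BFG$ of boundary words of $\beta$-good graphs of genus $g$ then satisfies
$$\vert\BFG\vert\ge q^{(1-d)n}\cdot e^{n/\log n}.$$
For each $w\in\BFG$ choose one such graph $Y_w$. Its branches have length at least $\sqrt{\log n}$, so it has at most $n\cdot2^{1+\tau/\sqrt{\log n}}\le n^2$ reduced paths of length $\tau$.

The number of indices $i$ with $r_i\in\BFG$ is a binomial random variable with mean $\lambda\ge\frac14e^{n/\log n}$. By Chebyshev's inequality it is at least $\lambda/2$ with probability at least $1-4/\lambda$. Call such an index {\em spoiled} if the conclusion of Proposition \ref{seams} fails for the graph $Z=Y_{r_i}$ and the relators $r_j$ with $j\neq i$. These relators are independent of $r_i$, so the expected number of spoiled indices is at most $\lambda e^{-cn}$. By Markov's inequality there are fewer than $\lambda/2$ of them with probability at least $1-2e^{-cn}$.

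Thus, with probability $1-O(e^{-n/\log n})$, there is an index $i_0$ with $r_{i_0}\in\BFG$ which is not spoiled. From here on the argument is deterministic. Write $w=r_{i_0}$ and $Y=Y_w$, and let $S$ be the closed surface of genus $g$ obtained by attaching a disc to $Y$ along $\D Y$. As $w$ is a relator, the labelling induces a homomorphism
$$f:\pi_1(S)\to G.$$
We will prove that $f$ is an injective quasi-isometric embedding.

\subsection*{Taut diagrams}
Let $\gamma$ be a reduced path in $Y$, not necessarily closed, and let $\alpha$ be a reduced word, possibly empty. Let $D$ be a van Kampen diagram over $r_1,\dots,r_N$ whose boundary reads the label of $\gamma$ followed by $\alpha^{-1}$. We refer to the two parts of its boundary as $\gamma$ and $\alpha$. We say that $D$ is {\em taut} if
\begin{enumerate}
\item it is reduced, that is, no edge has on its two sides faces with the same index at the same position, and
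\item there is no $p$ such that some edge of $\gamma$ is the $p$-th side of a face of index $i_0$ and is also, as an edge of $Y$, the $p$-th edge of $\D Y$.
\end{enumerate}

\begin{lem}\label{taut}
If $D$ is taut and has $k$ faces, then $\frac12(1-2d)\cdot kn\le\vert\alpha\vert$.
\end{lem}
\begin{proof}
We may assume that $k\ge1$. Cut the $1$-skeleton of $D$ at the vertices of valence other than two, at the endpoints of $\gamma$, and at the corners where the faces start reading their relators. Suppose that we cut at $v$ vertices and get $\sigma$ arcs. All the words involved are reduced, so only the endpoints of $\gamma$ can have valence one. Hence $2\sigma\ge3v-k-4$. Since $v-\sigma=1-k$, we get $\sigma\le4k+1\le5k$.

Each side of each arc lies on a face, on $\gamma$ or on $\alpha$. Call an arc {\em inner} if it has one side on a face and the other on a face or on $\gamma$. Adding the perimeters of the faces, we get
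\begin{equation}\label{eq perimeter}
kn\le\vert\alpha\vert+2\cdot(\text{total length of the inner arcs}).
\end{equation}

Consider first the inner arcs with a side on a face of index different from $i_0$. These are the seams of a system formed by the faces of index different from $i_0$. If both sides lie on such faces, then we have a seam of type (a), because $D$ is reduced. If the other side lies on $\gamma$ or on a face of index $i_0$, then the arc carries the label of a reduced path in $Y$, and we have a seam of type (b). The graph of this system is planar and $i_0$ is not spoiled. So these arcs have total length at most $(d+\epsilon)kn+5k\tau$.

Any other inner arc has one side on a face of index $i_0$, where it occupies an interval $I$. We claim that $I$ has length less than $\beta n$. Suppose not, so that $\D Y[I]$ is the only path in $Y$ with label $w[I]$. If the other side of the arc is on $\gamma$, then this part of $\gamma$ is $\D Y[I]$ or its reverse, contradicting condition (2) in the definition of tautness. Otherwise the other side occupies an interval $I'$ in a face of index $i_0$, and $w[I']=w[I]^{\pm1}$. If the sign is positive, then $\D Y[I']=\D Y[I]$, so $I'=I$ and $D$ is not reduced. If it is negative, then $\D Y$ runs over $\D Y[I]$ in both directions. This contradicts \eqref{eq both}, because branches have length at most $(\log n)^2<\beta n$. The claim follows.

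Altogether, \eqref{eq perimeter} gives
$$kn\le\vert\alpha\vert+2(d+\epsilon+5\beta)\cdot kn+10k\tau.$$
We have $2(\epsilon+5\beta)=\frac25(1-2d)$, and $10\tau\le\frac1{10}(1-2d)n$ for large $n$. The lemma follows.
\end{proof}

\subsection*{End of the proof}
Fix a base vertex in $Y$. Let $\xi\in\pi_1(S)$, and let $\alpha$ be a shortest word representing $f(\xi)$. Among all reduced closed paths $\gamma$ in $Y$ which represent $\xi$, and all van Kampen diagrams $D$ for the label of $\gamma$ followed by $\alpha^{-1}$, choose a pair for which the number $k$ of faces is minimal.

The diagram $D$ is taut. It is reduced, as is every diagram of minimal area. If condition (2) failed, we could replace the offending edge of $\gamma$ by the path which goes the other way around $\D Y$, and remove the corresponding face from $D$. The new path still represents $\xi$. Reducing it changes neither $\xi$ nor the element of $F$ that it reads, so we would have a pair with fewer faces.

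Next, we claim that $\gamma$ does not run twice over an edge of $D$. Such an edge would disconnect $D$. The part $\gamma_0$ of $\gamma$ between the two passages would then be the whole boundary of a subdiagram $D_0$. The label of $\gamma$ is reduced, so the label of $\gamma_0$ is reduced and non-empty, and $D_0$ has at least one face. But $D_0$ is a taut diagram for $\gamma_0$ and the empty word, and this contradicts Lemma \ref{taut}.

So, every edge of $\gamma$ has a face or $\alpha$ on its other side. By Lemma \ref{taut},
$$\vert\gamma\vert\le kn+\vert\alpha\vert\le\left(1+\frac2{1-2d}\right)\cdot\vert\alpha\vert.$$
If $f(\xi)$ is trivial, then $\gamma$ is constant and $\xi$ is trivial. Hence $f$ is injective. The same inequality bounds the length of $\xi$ linearly in terms of that of $f(\xi)$, so $f$ is a quasi-isometric embedding. This finishes the proof of Theorem \ref{main}.\qed

\section{Comments}\label{sec comments}
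We finish by discussing the two assumptions that our construction relies on.

\subsection*{What if $n$ is odd?}
Parity plays no role in Sections \ref{sec seams} and \ref{sec lift}, which is why Theorem \ref{lift} holds for all $n$. But a word of odd length is never a product of commutators, and so for odd $n$ every closed diagram has at least two faces. We expect the least genus to be asymptotically twice as large in that case, but we have not proved this. The issue is an artifact of asking all relators to have exactly the same length. If they are drawn from $\BFW(n-1)\cup\BFW(n)$, then a definite proportion of them have even length, and the arguments above give Theorem \ref{main} for all $n$ with only notational changes.

\subsection*{What about a bounded number of relators?}
In Section \ref{sec lift} we ruled out reduced closed diagrams over $r_1,\dots,r_N$, and hence also over any sublist. Letting $d$ tend to $0$, we get that if $G$ has a fixed number of random relators of length $n$, then
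$$\genus(G)\ge(1-o(1))\cdot\frac{n\log q}{4\log n}$$
with probability tending to $1$. Our upper bound does not extend to this model. We use $d>0$ to get \eqref{eq t}, and also to pass from a large set of good words to an actual relator. Calegari and Walker \cite{CW} do construct surface subgroups when there are few relators, and we do not know the least genus in that case.

\end{document}
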